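\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.5cm]{geometry}
\usepackage{enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\x}{\mathbf x}
\newcommand{\Lie}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sH}{\mathsf H}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\id}{id}
\newcommand{\step}[1]{\smallskip\noindent\textit{#1}\quad}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*}

\begin{document}

\title[Compactly supported Euler flows on closed manifolds]{Compactly supported stationary Euler flows\\ on every closed Riemannian three-manifold}
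\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed Riemannian three-manifold carries smooth, nonlocalizable stationary Euler flows supported in arbitrarily small balls. Nothing is assumed about the metric. Viewed as magnetohydrostatic equilibria, these flows have nested pressure surfaces and are stable according to the energy principle. They are deformations of a compactly supported flow in $\RR^3$ at which the second variation of the energy is positive modulo rigid motions. The main analytic tool is a tame inverse for the linearized equation, valid up to a free boundary where the velocity vanishes to infinite order. The method also applies to every closed surface.
\end{abstract}

\maketitle

\section{Introduction}

A stationary Euler flow on a Riemannian manifold $(N,\mathsf g)$ is a solution to
\begin{equation}\label{euler}
\nabla_uu+\nabla p=0,\qquad \Div u=0 .
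\end{equation}
The first nontrivial smooth solutions with compact support in $\RR^3$ were found by Gavrilov~\cite{Gav}; see also~\cite{CLV}. They are \emph{localizable}, meaning that $u\cdot\nabla p=0$. After the piecewise smooth examples of~\cite{DEP}, Enciso and Fern\'andez~\cite[Theorem~1.1]{EF} obtained smooth compactly supported flows in $\RR^3$ with $u\cdot\nabla p\not\equiv0$. All these constructions use the rotational symmetry of Euclidean space to reduce~\eqref{euler} to a problem in two variables. For analytic localizable flows, axial symmetry is in fact forced, under the hypotheses of~\cite{PS}.

A general metric has no Killing field on any open set. We show that the three-dimensional theorem of~\cite{EF} holds nevertheless for every metric on a closed manifold, and with a stronger conclusion. Call $u$ \emph{energetically stable} if
\begin{equation}\label{stable}
\frac{d^2}{d\tau^2}\Big|_{\tau=0}\int_N|(\varphi_\tau)_*u|^2\geq0
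\end{equation}
for every smooth family of volume-preserving diffeomorphisms with $\varphi_0=\id$. This is the second-order condition in the minimization problem of Arnold and Moffatt~\cite{Arn,Mof}. It is also the energy principle of~\cite{BFKK} for $u$ regarded as a magnetic field in an incompressible medium. It is not a statement about stability under the Euler evolution.

\begin{theorem}\label{thm:main}
Let $(N,\mathsf g)$ be any closed smooth Riemannian three-manifold, or Euclidean space. For every $\varepsilon>0$ there is a $C^\infty$ solution $(u,p)$ to~\eqref{euler}, supported in a ball of radius~$\varepsilon$, such that:
\begin{enumerate}
\item $u\cdot\nabla p\not\equiv0$.
\item The support is a smooth solid torus, in whose interior $u$ has no zeros. There, the Bernoulli function $p+\frac12|u|^2$ is critical only along a core curve, and its other level sets are nested invariant tori.
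\item $u$ is energetically stable.
\end{enumerate}
\end{theorem}

In particular, every closed Riemannian three-manifold carries a smooth magnetohydrostatic equilibrium with nonconstant pressure. Following Grad~\cite{Grad}, such equilibria were long expected to require symmetry. The recent counterexamples~\cite{GLT,Lan,EPP} live in toroidal domains of $\RR^3$ and do not extend smoothly by zero. On closed manifolds, asymmetric equilibria appear in~\cite{CDP}, where the metric is adapted to the field. For an arbitrary prescribed metric, the only smooth solutions we know of in the literature are the eigenfields of the curl. Their Bernoulli function is constant, and they cannot vanish on an open set.

Theorem~\ref{thm:main} rests on a nondegenerate flow in Euclidean space.

\begin{theorem}\label{thm:ring}
In $\RR^3$, the flow in Theorem~\ref{thm:main} can be chosen axisymmetric and such that equality holds in~\eqref{stable} only when $[u,\dot\varphi_0]=[u,Y]$ for a Killing field~$Y$.
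\end{theorem}

The two-dimensional counterpart follows from the same analysis.

\begin{theorem}\label{thm:surface}
Every closed Riemannian surface carries nonzero, smooth, energetically stable solutions to~\eqref{euler} supported in arbitrarily small discs.
\end{theorem}

We point out what is not proved. The support is located by minimizing a function on the frame bundle, and we do not know whether it can be placed in a prescribed open set. Dimensions four and higher are not treated. For a flat metric, Theorem~\ref{thm:surface} only gives radial flows, so it does not contain the planar theorem of~\cite{EF}.

\subsection{Strategy of the proof}

We look for $u$ as the image of a fixed field $\sqrt m\,D$ on a solid torus under a volume-preserving embedding. Here $D$ is a screw motion with Diophantine rotation number, and the radial density $m$ is flat at the boundary. An immersion is also the unknown in~\cite{EPP}, where an equation modulo angular averages is solved by Lax--Milgram and Nash--Moser arguments. Nilsson, Wahl\'en and Weber~\cite{NWW} combine a Diophantine direction, positivity of the second variation and anisotropic norms in a periodic slab. These two works are the closest to ours in method, but in neither does the velocity vanish at the boundary.

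\subsubsection*{First idea: Unweighted estimates at a flat boundary}
The energy controls the linearized problem only with the weight $m$, which is too weak for a nonlinear iteration. Near the boundary, however, the normal displacement satisfies a system that behaves like a parabolic equation, with the radius as time. A pair of differential inequalities removes the weight (Proposition~\ref{prop:inverse}).

\subsubsection*{Second idea: A column with small tension and small torque}
A thin tube of fluid responds to bending like an elastic rod. It closes into a ring only if its tension nearly vanishes, as in Shafranov's ring confined by external pressure~\cite{Sha}. A twisted ring buckles unless its torque is small~\cite{Mic}. We obtain both properties by concentrating $m$ in a core of radius $b\ll1$. A Riccati form of Newcomb's analysis~\cite{New} shows that this column is stable apart from long bending waves (Proposition~\ref{prop:column}).

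\subsubsection*{The Euclidean case}
We bend the column to a curvature of order $\sqrt b$. This is small enough to be a perturbation, and large enough for the bending stiffness to dominate the torque. Section~\ref{sec:ring} contains this construction.

\subsubsection*{The case of closed manifolds}
A small copy of the ring can be corrected, at each point and in each orientation, up to five Lagrange multipliers. These vanish where the energy is least (Section~\ref{sec:closed}). Reductions of this kind are familiar from constant mean curvature spheres and overdetermined problems~\cite{Ye,FM}.

\section{A Lagrangian formulation on a fixed domain}\label{sec:form}

\subsection{The reference column and the equation}

For $0<k\leq1$, let
\[
M=\{y\in\RR^2:|y|\leq1\}\times\RR/(2\pi k^{-1}\mathbb Z),
\]
and let $M_2$ be the same set with $|y|\leq2$. The cylindrical coordinates are $(r,\theta,z)$, and $s=r^2/2$. The flat metric is $G_0$, and divergences refer to its volume form $dV$. Integrals over $M$ are normalized so that $\int F=\int_0^1F\,r\,dr$ for radial $F$.

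For small $b>0$, put $L=\log(1/b)$, $\delta=L^{-2}$, $r_b=(b^2+r^2)^{1/2}$ and
\[
m=r_b^{-4}\chi,\qquad \chi=r_b^{-2\delta}\exp\bigl(1-(1-r^2)^{-2}\bigr),\qquad h=-m/\partial_sm .
\]
Then
\begin{equation}\label{h}
\frac1h=\frac4{r_b^2}+\nu,\qquad \nu=\frac{2\delta}{r_b^2}+\frac4{(1-r^2)^3}\geq\frac\delta{3h}.
\end{equation}
Thus $h$ is smooth on $M$ and vanishes to third order at $r=1$. Let
\[
D=\partial_\theta+\beta\partial_z,\qquad b\leq\beta\leq bL,
\]
where $\iota=\beta k$ is a quadratic irrational.

Rotations in $\theta$ and translations in $z$ act on tensors. We write $\av\cdot$ for the average under this torus action, and $\Pi=1-\av\cdot$. On the Fourier mode $e^{i(n\theta+Kz)}$, the Lie derivative $\Lie_D$ is multiplication by $i\sigma$, where $\sigma=n+\beta K$. We work either with all tensors or with those independent of $z$. The letter $B$ denotes a number $B\geq L$ such that $|n+j\iota|\geq B^{-1}(|n|+|j|)^{-1}$ for all nonzero modes $(n,jk)$ of the class in use. Hence $\Lie_D^{-1}\Pi$ loses one angular derivative in $L^2$. In the $z$-independent class any $B\geq L$ will do.

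Fix a nonzero $\mu_*\in C_c^\infty(\frac12,1)$ with $\mu_*\geq0$, and set $\mu_0=b^2\mu_*(r/b)$. The Lagrange multipliers will lie in a space $\mathcal U$ spanned by some of the products of $\mu_0\cos\theta$ or $\mu_0\sin\theta$ with $1$, $\cos kz$ or $\sin kz$.

Let $G$ be a metric on $M_2$ with volume form $dV$. The unknown is $\x=(X-\id,\pi,\mu)$, where $X:M\to M_2$ is near the inclusion, $\pi\in C^\infty(M)$ and $\mu\in\mathcal U$. We require that $\av\pi=0$ and that the vector field $\av{X-\id}$ be radial. With $g=X^*G$, define the one-forms
\[
A=\Lie_D(gD)-\tfrac12d\bigl(g(D,D)\bigr),\qquad E=A+d(h\pi)-\pi\,ds+d(\mu\circ X).
\]
The form $A$ is $g$-dual to the acceleration $\nabla_DD$. Moreover, $\av E=e\,ds$ with $e=\partial_s\av{\mu\circ X-\frac12g(D,D)}$. Our equation is
\[
\cF(\x):=\Bigl(\Pi E,\ \det dX-1,\ \bigl(\textstyle\int m\,\tilde\mu\circ X\bigr)_{\tilde\mu\in\mathcal U}\Bigr)=0 .
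\]
For $G=G_0$ it has the solution $\x=0$, which we call the \emph{column}. At any zero of $\cF$,
\begin{equation}\label{force}
mA+dp=-m\,d(\mu\circ X),\qquad p:=mh\pi+\int_s^{1/2}me\,ds .
\end{equation}

\begin{lemma}\label{lem:rec}
Suppose that $(M_2,G)$ is isometrically embedded in $N$, that $\cF(\x)=0$ with $\mu=0$, and that $X$ is an embedding. Then $u=X_*(\sqrt m\,D)$ and $p\circ X^{-1}$, extended by zero, form a smooth solution to~\eqref{euler}. Its Bernoulli function depends only on $s$, with derivative
\begin{equation}\label{bern}
\frac mh\Bigl(h\,\partial_s\av{g(D,D)}-\tfrac12\av{g(D,D)}\Bigr).
\end{equation}
If $u\cdot\nabla p\equiv0$, then the core $X(\{r=0\})$ is a closed geodesic.
\end{lemma}

\begin{proof}
Since $Dm=0$ and $X$ preserves volume, \eqref{force} gives~\eqref{euler}. Both $\sqrt m$ and $p$ are flat at $r=1$, so the extensions are smooth. The Bernoulli function is constant along $D$, so it equals its average, and this gives~\eqref{bern}. If $Dp=0$, then $p$ also equals its average. Hence $dp=0$ on the core, and $A$ vanishes there.
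\end{proof}

\subsection{The linearized equation}

Define functions $c_1(s)$, $c_2(s)$ by $d\av{gD}=ds\wedge(c_1d\theta+c_2dz)$, and put
\[
\gamma=c_1d\theta+c_2dz-d(D^{-1}\pi),\qquad \mathsf o=ds\wedge\gamma,\qquad \kappa=-e-(1-\partial_sh)\pi .
\]
The two-form $\mathsf o$ is smooth and closed on $M$. The list $\mathbf c=(g-G_0,\,c_1-2,\,c_2,\,D^{-1}\pi,\,\kappa-1)$ vanishes for the column. For a variation $\dot\x=(dX\,\xi,\dot\pi,\dot\mu)$, set
\begin{equation}\label{vars}
w=\Lie_D\xi,\qquad \eta=\xi(s),\qquad \varpi=\Pi(\dot\pi-\xi(\pi)),\qquad q=h\varpi-\Pi(\kappa\eta).
\end{equation}
Let $\ell(\xi)\in\mathcal U^*$ be given by $\ell_{\tilde\mu}(\xi)=\int m\,\xi(\tilde\mu\circ X)$, and define
\[
\mathcal A\dot\x=\Bigl(\Lie_D(gw)+\Pi\bigl(i_w\mathsf o-\eta\,d\pi+d(\dot\mu\circ X)\bigr)+dq-\varpi\,ds,\ \ \Div\xi,\ \ \ell(\xi)\Bigr).
\]

\begin{lemma}\label{lem:lin}
We have
\[
\cF'(\x)\dot\x-\mathcal A\dot\x=\bigl(\Pi(\Lie_\xi\cF_1+i_w\Lie_D^{-1}d\cF_1),\ \Div(\cF_2\xi),\ 0\bigr).
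\]
\end{lemma}

\begin{proof}
Since $\dot g=\Lie_\xi g$ and $A$ depends naturally on $(g,D)$, we have $\dot A=\Lie_\xi A+\Lie_D(gw)+i_wd(gD)$. With $\pi_1=\dot\pi-\xi(\pi)$, it follows that
\[
\dot E=\Lie_\xi E+\Lie_D(gw)+i_wd(gD)-\eta\,d\pi+d\bigl(h\pi_1+(1-\partial_sh)\pi\eta+\dot\mu\circ X\bigr)-\pi_1ds .
\]
Now $\Lie_\xi E=\Lie_\xi\cF_1+d(e\eta)$. Also $d\cF_1=\Lie_Dd(gD)-d\pi\wedge ds$, so that $d(gD)=\mathsf o+\Lie_D^{-1}d\cF_1$. Applying $\Pi$ gives the first component. The variation of $\det dX$ is $\Div((\det dX)\xi)$, and the last component is immediate.
\end{proof}

Let $\cH$ be the completion of the smooth divergence-free fields on $M$ with $\av\xi=0$, subject to no boundary condition, in the norm
\[
\|\xi\|^2=\int m\bigl(|w|^2+\eta^2/h\bigr).
\]
The average of a divergence-free field has the form $a_1(s)\partial_\theta+a_2(s)\partial_z$, for which $w=\eta=0$. We therefore identify any smooth divergence-free $\xi$ with $\Pi\xi\in\cH$. On this space $\ell_{\tilde\mu}(\xi)=\int mh^{-1}\eta\,\tilde\mu\circ X$, so $\ell$ is bounded. Let $Q(\cdot,\cdot)$ be the symmetric form associated with
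\[
Q(\xi)=\int m\bigl(g(w,w)+2\eta\,\gamma(w)+\kappa\eta^2/h\bigr).
\]
We have $i_w\mathsf o-\eta\,d\pi=\Lie_D(\eta\gamma)-\gamma(w)ds$ and $m(dq-h^{-1}q\,ds)=d(mq)$. Integration by parts then gives, for smooth $\xi,\tilde\xi\in\cH$,
\begin{equation}\label{weak}
-\int m\,(\mathcal A_1\dot\x)(\tilde\xi)=Q(\xi,\tilde\xi)-\ell_{\dot\mu}(\tilde\xi).
\end{equation}

We write a Fourier mode as $\xi=(Re_r+iUe_\theta+iVe_z)e^{i(n\theta+Kz)}$. It is divergence free when
\begin{equation}\label{div}
(rR)_r=nU+KrV .
\end{equation}
With $\Lambda=r^2/h$, the norm and the form $Q_0$ of the column are
\begin{equation}\label{Q0}
\|\xi\|^2=\int m\bigl(\sigma^2(R^2+U^2+V^2)+\Lambda R^2\bigr),\qquad Q_0(\xi)=\|\xi\|^2-4\sigma\int mRU .
\end{equation}
Here $R,U,V$ are taken real, since their real and imaginary parts decouple.

\begin{lemma}\label{lem:bdd}
A form of the same type as $Q$, with arbitrary coefficients $g$, $\kappa$ and $\gamma=c(s)d\theta+\gamma_1$, is bounded by
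\[
C\sup\bigl(|g|+|\kappa|+|c|+b^2|\partial_sc|+r_b|\gamma_1|\bigr)\,\|\xi\|^2 ,
\]
with $C$ absolute.
\end{lemma}

\begin{proof}
Since $h\leq r_b^2$, Cauchy--Schwarz handles everything except the term with $d\theta$ near $r=0$. After a cutoff, this term is a sum over modes of $\sigma\int\tilde cRU$, where $\tilde c$ is supported in $r\leq b$. Up to the supremum above, $|\tilde c|\leq Cb^{-4}$ and $|\tilde c_r|\leq Crb^{-6}$. The bound is clear if $|\sigma|\geq\frac12$. If $|\sigma|<\frac12$ and $n\neq0$, then $|K/n|\leq2/b$, and~\eqref{div} gives
\[
\sigma\int\tilde cRU=-\frac\sigma{2n}\int r\tilde c_rR^2-\frac Kn\int\tilde c\,rR\,\sigma V=O(\|\xi\|^2).
\]
If $n=0$, then $(rR)_r=r\sigma V/\beta$, and so $\int_0^bR^2r\,dr\leq\int_0^b\sigma^2V^2r\,dr$.
\end{proof}

\subsection{Variations of the energy}

The energy of $X_*(\sqrt m\,D)$ is a constant multiple of $\mathcal E(X,G)=\frac12\int m\,g(D,D)$. Along a family of volume-preserving maps with velocity $dX\,\xi$, its derivative is $-\int mA(\xi)$. At a zero of $\cF$, we thus obtain from~\eqref{force} and~\eqref{weak} that
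\begin{equation}\label{var}
\dot{\mathcal E}=\ell_\mu(\xi);\qquad\text{if }\mu=0,\quad -\int m\dot A(\tilde\xi)=Q(\xi,\tilde\xi)\quad\text{and}\quad\ddot{\mathcal E}=Q(\xi).
\end{equation}
Energetic stability therefore means $Q\geq0$.

We shall often vary the chart instead of $X$. Let $\Phi_\tau$ be volume-preserving immersions of a neighborhood of $X(M)$ into a fixed Riemannian manifold, with induced metrics $G_\tau$ that equal $G$ at $\tau=0$. Let $\xi_\Phi$ be the initial velocity of $\Phi_\tau\circ X$, pulled back to $M$. Put $\dot g=X^*\dot G$ and $\ddot g=X^*\ddot G$. If $\mu=0$, then for all $\xi\in\cH$,
\begin{equation}\label{chart}
Q(\xi_\Phi+\xi)=Q(\xi)+2\mathcal C(\dot g,\xi)+\tfrac12\int m\,\ddot g(D,D),
\end{equation}
where
\[
\mathcal C(\dot g,\xi)=\tfrac12\int m\,(\Lie_\xi\dot g)(D,D)=\int m\Bigl(\dot g(D,w)+\frac\eta{2h}\dot g(D,D)\Bigr).
\]
For smooth $\xi$, this follows by differentiating $\mathcal E(X\circ\phi_\tau,G_\tau)$ twice. Here $X\circ\phi_\tau$ stands for $X$ followed by the flow of a divergence-free extension of $X_*\xi$. Since $|D|\leq Lr_b$, we have
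\begin{equation}\label{Cbound}
|\mathcal C(\dot g,\xi)|\leq L^C\sup|\dot g|\,\|\xi\|,\qquad \int m|\ddot g(D,D)|\leq L^C\sup|\ddot g| .
\end{equation}
For the column, these identities require no arithmetic condition on $\iota$.

\section{Solvability up to the flat boundary}\label{sec:solv}

\subsection{Scaled norms}

Let $\cZ$ denote any of $r\partial_r$, $\partial_\theta$, $k^{-1}\partial_z$. For a quantity $F$ of degree $d$, written in Cartesian components, set
\[
|F|_l=\max_{6i+j\leq6l}\ \sup r_b^{\,i-d}\,|\nabla_y^i\cZ^jF| .
\]
The degree is $2$ for $h,q,\mu$, it is $1$ for $X-\id$, $\xi$, $w$, $E$, it is $-1$ for $c_2$, and it is $0$ for the other coefficients and unknowns. By Lemma~\ref{lem:bdd},
\begin{equation}\label{QQ0}
|Q(\xi)-Q_0(\xi)|\leq C|\mathbf c|_2\|\xi\|^2 .
\end{equation}

On $r\geq b/2$, the norm $|\cdot|_l$ is a weighted $C^{6l}$ norm in $(\log r,\theta,kz)$, and the usual smoothing applies. On $r\leq b$, we smooth along the commuting flows of the fields $\cZ$ at scale $\lambda^{-1/6}$, and by a radial convolution in $y$ at scale $b/\lambda$. Patching gives operators $S_\lambda$ that commute with the isometries of $M$, and hence preserve our normalizations. They satisfy
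\[
|S_\lambda F|_{l+l'}\leq C\lambda^{l'}|F|_l,\qquad |F-S_\lambda F|_l\leq C\lambda^{-l'}|F|_{l+l'} ,
\]
uniformly in $b$ and $k$. Interpolation inequalities follow. So do tame estimates, with a fixed loss, for products and compositions, and therefore for $\cF$ and $\mathbf c$.

In this section, $\lesssim$ allows a factor $(2B)^C$, where $C$ depends only on the order of differentiation and on the norms $|G|_l$.

\subsection{The tame inverse}

For a large absolute integer $a$ and a small absolute $\varepsilon_0>0$, consider the hypothesis
\begin{equation}\label{H}\tag{H}
\begin{gathered}
|\x|_a+|\mathbf c|_2\leq\varepsilon_0,\qquad Q\geq B^{-1}\|\cdot\|^2\ \text{ on }\ker\ell,\\
\ell:\cH\to\mathcal U^*\text{ has a right inverse of norm at most }B .
\end{gathered}
\end{equation}

\begin{proposition}\label{prop:inverse}
Assume~\eqref{H}. For smooth $f=(f_1,f_2,f_3)$ with $\av{f_1}=0$, the equation $\mathcal A\dot\x=f$ has a unique normalized smooth solution, and
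\[
|\dot\x|_l\lesssim|f|_{l+a}+|\x|_{l+a}|f|_a,\qquad l\geq0 .
\]
\end{proposition}

\begin{proof}
The field $y\int_0^1f_2(ty,z)\,t\,dt$ has divergence $f_2$ and obeys tame bounds. Subtracting it from $\xi$, we may assume $f_2=0$. Adding $a_1(s)\partial_\theta+a_2(s)\partial_z$ to $\xi$, with $\varpi$ fixed, does not change $\mathcal A\dot\x$. It changes $\av{dX\,\xi}$ by $a_1r^{-1}\av{X\cdot e_r}\partial_\theta+a_2\partial_z$. So the normalization determines $a_1$ and $a_2$ at the end, with tame bounds, and we may look for $\xi\in\cH$. By~\eqref{weak}, we must solve
\begin{equation}\label{LM}
Q(\xi,\tilde\xi)-\ell_{\dot\mu}(\tilde\xi)=\int m\,(\Lie_D^{-1}f_1)(\tilde w)\quad\text{for all }\tilde\xi\in\cH,\qquad \ell(\xi)=f_3 .
\end{equation}
By~\eqref{H} and the Lax--Milgram theorem, this problem has a unique solution $(\xi,\dot\mu)$, and the solution operator has norm $\lesssim1$.

Fix an order $l_*$, normalize $|f|_a=1$, and define $\lambda\geq1$ by $\lambda^{l_*}=1+|f|_{l_*+a}+|\x|_{l_*+a}$. For $a$ large, interpolation shows that the scaled derivatives $\nabla_y^i\cZ^j$ of the coefficients, of $f$ and of $\Lie_D^{-1}f_1$ are $\lesssim\lambda^{(i+j/6-1)_+}$, for $i+j/6\leq l_*+1$. We shall prove
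\begin{equation}\label{goal}
|(\xi,q,\varpi)|_{l_*-4}\lesssim\lambda^{l_*}.
\end{equation}
In view of~\eqref{vars}, this gives the proposition after increasing $a$. We treat three regions in turn.

\step{1. Conormal derivatives.}
Fix $s_1<\frac12$. Cut off $r\partial_r$ so that it is unchanged for $s\leq s_1$ and vanishes near $\partial M$. This field, $\partial_\theta$ and $k^{-1}\partial_z$ generate an abelian group $\phi_\tau$, $\tau\in\RR^3$, which preserves $D$ and permutes the tori $\{s=\text{const}\}$. It acts on $\cH$ by $\xi^\tau=J_\tau\phi_\tau^*\xi$, where $J_\tau(s)$ is the Jacobian. Then $w^\tau=J_\tau\phi_\tau^*w$ and $\eta^\tau=\eta\circ\phi_\tau$.

A change of variables shows that $(\xi^\tau,\dot\mu)$ solves a problem of the form~\eqref{LM} with transformed coefficients. The coefficient of $d\theta$ in $\gamma$ is again a function of $s$. By Lemma~\ref{lem:bdd}, the transformed operator and data are smooth in $\tau$, with $j$th derivatives $\lesssim\lambda^{j/6}$ at $\tau=0$. Hence $\tau\mapsto\xi^\tau\in\cH$ is smooth, with the same bounds.

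Testing~\eqref{LM} with compactly supported fields yields $q$, with $\av q=0$, such that $\mathcal A_1\dot\x=f_1$ holds in the sense of distributions in $\{r<1\}$, with $\varpi$ defined by $h\varpi=q+\Pi(\kappa\eta)$. Evaluating this equation on $D$ gives
\[
q=D^{-1}\bigl(f_1(D)\bigr)-\Pi\bigl(g(w,D)+\eta\gamma(D)+\dot\mu\circ X\bigr).
\]
Therefore
\begin{equation}\label{con}
\Bigl(\int_{\{s\leq s_1\}}m\,\bigl|\cZ^j(w,\ \eta/r_b,\ q/r_b)\bigr|^2\Bigr)^{1/2}\lesssim\lambda^{j/6}.
\end{equation}
For purely angular derivatives the integral may be taken over all of $M$. Since $\xi=\Lie_D^{-1}w$, Sobolev embedding on dyadic annuli proves~\eqref{goal} where $r\geq b/2$ and $s\leq s_1$.

\step{2. The core.}
On $r\leq b$, rescale $y$ by $b$. Call an expression \emph{angular} if it is a combination, with smooth coefficients, of derivatives of $(\xi,q)$ in $\theta$ and $z$ only, possibly involving $\Pi$. Up to data, the equation gives $dq$ as an angular expression of order two. Its exterior derivative reads
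\[
\Lie_Dd(gw)=df_1-\Pi(\Lie_w\mathsf o-d\eta\wedge d\pi)+d\varpi\wedge ds .
\]
The terms after $df_1$ are also angular, of order at most two. This is clear for $d\varpi\wedge ds$. Next, $\mathsf o=i_{\mathsf j}dV$, where $\mathsf j$ is a smooth combination of $\partial_\theta$ and $\partial_z$, and $\Lie_w\mathsf o=i_{[w,\mathsf j]}dV$. Finally, $\Div\xi=0$ gives
\[
\partial_{y_i}\eta=\xi_i+\sum_{j=1}^2(y_j\partial_{y_i}-y_i\partial_{y_j})\xi_j-y_i\partial_z\xi_3 .
\]
We invert $\Lie_D$ and use $\av w=0$. This controls $d\bigl(G_0w+\Pi((g-G_0)w)\bigr)$ by three angular derivatives of $(\xi,q)$, while $\Div w=0$.

Now apply the $L^2$ div--curl estimate in $y$, after a radial cutoff whose gradient is supported in $r\geq b/2$. The top-order term containing $g-G_0$ is absorbed, because $|g-G_0|\leq\varepsilon_0$. Radial mollifiers commute with $\Pi$, so Friedrichs' lemma justifies the estimate. Thus one derivative of $(\xi,q)$ in $y$ costs at most four angular derivatives. Differentiate the system, and use induction on $i$ and, for fixed $i$, on $j$. This bounds $\nabla_y^i\cZ^j(\xi,q)$ in the rescaled $L^2$ norm by $\lesssim\lambda^{i+(j+1)/6}$. Sobolev embedding gives~\eqref{goal} on $r\leq b$.

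\step{3. The system near the boundary.}
We use the coordinates $(s,\theta,z)$. A prime denotes $\partial_s$, the index $T$ denotes the $(\theta,z)$ components, and $\|\cdot\|_s$ is the normalized $L^2$ norm on a torus. With $\hat\varpi=\varpi+\Pi\gamma(w)$, the equations become
\begin{equation}\label{edge}
\Lie_D(gw-F)+dq=\hat\varpi\,ds,\qquad h\hat\varpi=q+\Pi(\kappa\eta+H),\qquad \Div\xi=0,
\end{equation}
where $F=\Lie_D^{-1}f_1-\eta\gamma$ and $H=h\gamma(w)$. In particular,
\begin{equation}\label{closed}
(gw-F)_T=-d_TD^{-1}q+c(s),
\end{equation}
and the constant form $c(s)$ is determined by $\av{w^T}=0$.

We first claim that, for every derivative $\partial^\alpha$,
\begin{equation}\label{decay}
\sqrt m\,\|\partial^\alpha(w,\eta,q)\|_s\to0\qquad\text{as }s\to\tfrac12 .
\end{equation}
By~\eqref{closed} and $w^s=D\eta$, the field $w$ is obtained from $(\eta,q)$ and the data by operators of finite order on each torus, uniformly in $s$. The same is then true of $\eta'$ and of $m^{-1}(mq)'-h^{-1}\Pi(\kappa\eta)$. By Step~1, all angular derivatives of $\eta$ and $q$ lie in $L^2(m)$. Integrate $\eta'$ outward and $(mq)'$ inward from the boundary. This gives $(\eta,q)=O(m^{-1/2})$ in every Sobolev norm on the tori. The same two integrations improve $O(m^{-1/2}h^i)$ to $O(m^{-1/2}h^{i+1})$. Each derivative in $s$ costs at most a factor $1/h$, so~\eqref{decay} follows.

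Next, consider any solution with zero averages to a system of the form~\eqref{edge}. On each torus, let $Y$ minimize $\av{g(Y,Y)}$ among the tangent fields with $\av Y=0$ and $\Div_TY=w^s$. Then $(gY)_T$ is closed. Put
\[
I=\av{q\eta},\qquad \cN=\av{g(Y,Y)}\approx\|w^s\|_{\dot H^{-1}}^2 .
\]
Let $\partial$ denote any of $\partial_s$, $\partial_\theta$, $k^{-1}\partial_z$, and let $I_\alpha$, $\cN_\alpha$ be the same quantities for $\partial^\alpha(\xi,q)$. From now on the constants $C$ are independent of $B$. We have
\begin{gather}
hI'-I=h\av{g(w,w)-F(w)}+\av{\kappa\eta^2+H\eta},\label{ea}\\
|\cN'-2I|\leq C\bigl(\cN+\sqrt\cN\,\|F\|_s\bigr),\label{eb}\\
\|w\|_s\leq C\Bigl(\|F\|_s+\sum_{|\alpha|=1}\sqrt{\cN_\alpha}\Bigr),\qquad \|q\|_s\leq C(\|w\|_s+\|F\|_s).\label{ec}
\end{gather}
Identity~\eqref{ea} is the first equation in~\eqref{edge} paired with $h\xi$. For~\eqref{eb}, note that $Y'+w^T$ has zero mean and zero divergence on the torus, so it is orthogonal to closed forms. Hence
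\[
\tfrac12\cN'=-\av{g(w,Y)}+\av{g(Y,\partial_s)\Div_TY}+O(\cN).
\]
By~\eqref{closed}, the first term is $I-\av{F(Y)}$. In the second, write $g(Y,\partial_s)=Y_aW^a$, where $Y_a$ are the components of $(gY)_T$ and $W$ is the $g$-orthogonal projection of $\partial_s$ to the torus. Integrate by parts and use $\partial_bY_a=\partial_aY_b$. The result is $-\frac12\av{W(g(Y,Y))}+O(\cN)=O(\cN)$.

For~\eqref{ec}, the angular $\cN_\alpha$ control $\|w^s\|_s^2$. Pairing~\eqref{closed} with the sum of $w^T$ and the minimizer associated with $\partial_sw^s$ then controls $w^T$. Lastly, $q=-\Pi((gw-F)(D))$.

\step{4. Removing the weight.}
For $|\alpha|=j$, the derivative $\partial^\alpha(\xi,q,\hat\varpi)$ solves~\eqref{edge} with
\[
F_\alpha=\partial^\alpha F-[\partial^\alpha,g]w,\qquad H_\alpha=\partial^\alpha H+[\partial^\alpha,\kappa]\eta-[\partial^\alpha,h]\hat\varpi .
\]
With $\mathsf M_j=(2B)^{C_j}\lambda^{j/6+1}$, set
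\[
I_j=\sum_{|\alpha|=j}I_\alpha,\qquad \cN_j=\sum_{|\alpha|=j}\cN_\alpha+\|\partial^{j-1}\eta\|_s^2+\mathsf M_j^2,
\]
where terms of negative order are omitted. We prove by induction on $j$ that
\begin{equation}\label{ind}
\|\partial^{j-1}(w,\eta,q)\|_s^2\leq C\cN_j\leq C'\mathsf M_j^2\qquad\text{on }[s_0,\tfrac12),
\end{equation}
where $s_0$ depends only on $l_*$. We take $s_1>s_0$ in Step~1.

If $C_j$ is large, the induction hypothesis bounds by $\mathsf M_j$ the data and all terms with at most $j-2$ derivatives on $(w,\eta,q)$. The remaining terms have at most two derivatives on a coefficient, so their constants do not depend on $B$. Thus~\eqref{ec}, applied at order $j-1$, gives the first inequality in~\eqref{ind}. Using also $\hat\varpi=q'+D((gw-F)(\partial_s))$, we find
\begin{align*}
\|F_\alpha\|_s&\leq C\bigl(\|\partial^j\eta\|_s+\sqrt{\cN_j}\bigr),\\
\|H_\alpha\|_s&\leq C(h+|h'|)\bigl(\|\partial^jw\|_s+\|\partial^j\eta\|_s\bigr)+C\sqrt{\cN_j}.
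\end{align*}
Now $\kappa\geq\frac12$, and $(h')^2=o(h)$ at the boundary. For $s_0$ close to $\frac12$, \eqref{ea} and~\eqref{eb} therefore give, with $\mathcal D=\frac14\|\partial^j\eta\|_s^2$,
\[
hI_j'\geq I_j+\mathcal D-C\cN_j,\qquad \cN_j'\leq2I_j+\mathcal D+C\cN_j .
\]
We may assume that $10Ch\leq1$ and $-1\leq h'\leq0$. Then $Z=I_j-2C\cN_j$ satisfies $hZ'\geq(1-4Ch)Z$. Hence $me^{4Cs}Z$ is nondecreasing. It tends to zero by~\eqref{decay}, so $I_j\leq2C\cN_j$. Consequently $P=\cN_j-hI_j$ satisfies
\[
P\geq\tfrac45\cN_j,\qquad P'\leq(1-h')I_j+2C\cN_j\leq8CP .
\]
By~\eqref{con}, $P(s_0)\leq C\mathsf M_j^2$, and Gronwall's inequality completes the proof of~\eqref{ind}. We recover $\xi=\Lie_D^{-1}w$, and $\hat\varpi$ from the formula above. Sobolev embedding gives~\eqref{goal} for $s\geq s_0$.
\end{proof}

\subsection{The nonlinear problem}

We use the Nash--Moser scheme with quadratic error; see~\cite{Ham}. We include the proof because we need the dependence on $B$.

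\begin{proposition}\label{prop:NM}
Suppose that~\eqref{H} holds whenever $|\x-\x_0|_a\leq B^{-1}$. Given $l\geq2a$ and $0<\vartheta<\frac12$, there is $C$, depending only on $l,\vartheta$ and the norms of $G$ and $\x_0$, with the following property. If $|\cF(\x_0)|_0\leq\epsilon\leq(2B)^{-C}$, then $\cF$ has a smooth zero, constructed independently of $l$ and $\vartheta$, with
\[
|\x-\x_0|_l\leq\epsilon^{1-\vartheta}.
\]
It depends continuously on parameters for which the hypotheses hold uniformly. If only $G$ varies, and does so smoothly, then the dependence is $C^1$ in every norm.
\end{proposition}

\begin{proof}
Put $\lambda_j=\epsilon^{-(5/4)^j}$, $v_j=-\mathcal A(\x_j)^{-1}\cF(\x_j)$ and $\x_{j+1}=\x_j+S_{\lambda_j}v_j$. As long as $|\x_j-\x_0|_{2a}\leq B^{-1}$, the tame estimates give, for any $l'$,
\[
|v_j|_{l'}+|\cF(\x_j)|_{l'}\lesssim1+|\x_j|_{l'+2a},\qquad 1+|\x_{j+1}|_{l'+2a}\lesssim\lambda_j^{2a}(1+|\x_j|_{l'+2a}).
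\]
If $\lambda_0$ exceeds the implicit constants and $1+|\x_0|_{l'+2a}$, induction gives $1+|\x_j|_{l'+2a}\leq\lambda_j^{8a+4}$. The exponent does not depend on $l'$, which we fix large in terms of $l$ and $\vartheta$.

Assume that $|\cF(\x_j)|_0\leq\lambda_j^{-1}$. Interpolation gives first $|\cF(\x_j)|_a\leq\lambda_j^{-1+\vartheta/4}$ and then $|v_j|_l\leq\lambda_j^{-1+\vartheta/2}$. By Lemma~\ref{lem:lin} and Taylor's formula,
\[
|\cF(\x_{j+1})|_0\lesssim\lambda_j^{-2+\vartheta}+\lambda_j^{9a+5-l'},
\]
so $|\cF(\x_{j+1})|_0\leq\lambda_{j+1}^{-1}$. The induction closes, and summing the increments gives the estimate. For any larger $l'$ the high norms are still $O(\lambda_j^{8a+5})$, so interpolation gives convergence in all norms. By uniqueness and the tame bounds, $\mathcal A^{-1}f$ is continuous in the parameters. Hence so are the iterates and their uniform limit.

At a zero, $\cF'=\mathcal A$. Let $v$ be the difference of the solutions at parameter values $t+\Delta t$ and $t$. In each norm $|\cdot|_l$, Taylor's formula gives
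\[
v=-\mathcal A^{-1}\partial_t\cF\,\Delta t+O\bigl(|\Delta t|^2+|v|_{l+2a}^2\bigr).
\]
By interpolation $|v|_{l+2a}^2=O(|v|_0^{3/2})$, and the $C^1$ dependence follows.
\end{proof}

\section{Positivity for the straight column}\label{sec:column}

Define
\[
T_0=\int mr^2,\qquad T=2\beta^2\int m-T_0 .
\]
The number $T$ measures the tension of the column. Since $r_b^{-2\delta}=1+O(1/L)$, we have $T_0=L+O(1)$ and $2\int m=b^{-2}(1+O(1/L))$. From now on
\[
|T|\leq b^{1/3},\qquad\text{so that}\qquad \beta^2=b^2(L+O(1)).
\]
An integration by parts gives $\beta^2\int m\Lambda=T+T_0$. For a mode with $n=\pm1$, let $\bar R$ be the mean of $R$ with respect to $\mu_0mh^{-1}r^2dr$. A field is \emph{centered} if $\bar R=0$ in all such modes. The constants $c,C>0$ below are absolute, and $b$ is small.

\begin{proposition}\label{prop:column}
Let $\xi$ be a mode with $n\geq0$, $K\in\RR$ and $(n,K)\neq(0,0)$.
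\begin{enumerate}
\item If $n\neq1$, or $\bar R=0$, or $|K|\geq4/\beta$, then $Q_0(\xi)\geq L^{-C}\|\xi\|^2$.
\item If $n=1$ and $b^{1/10}\leq|K|\leq4/\beta$, then $Q_0(\xi)\geq c\min\{K^2,K^4\}\bar R^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
\step{1. Two easy cases.}
By~\eqref{h} and~\eqref{Q0},
\[
Q_0=\int m\bigl(\sigma^2R^2+(\sigma U-2R)^2+\sigma^2V^2+(\nu r^2-4b^2/r_b^2)R^2\bigr).
\]
If $n=0$, then $\sigma V=\beta(R_r+R/r)$. As $m$ decreases, $\int m\sigma^2V^2\geq\beta^2\int mR^2/r^2$. Since $\beta\geq4b$ and $\nu r^2+4b^2/r^2\geq c\delta(1+\Lambda)$, assertion~(i) follows.

For $n\geq1$, put
\[
K_1=K/n,\qquad t=\beta K_1,\qquad Y=K_1^2r^2,\qquad x=(1+Y)^{-1},
\]
so that $\sigma=n(1+t)$. If $|t|\geq4$, then $|\sigma|\geq3$ and $Q_0\geq\frac13\|\xi\|^2$. We assume henceforth that $|t|\leq4$.

\step{2. Completing squares.}
Given a function $\sH(r)$ with $0\leq Y\sH\leq1$, let $\psi=(1-t)(1-Y\sH)$. Add to $Q_0$ the vanishing integral $(1+t)\int_0^1(m\psi r^2R^2)_r\,dr$, and use~\eqref{div}. This gives
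\begin{equation}\label{squares}
Q_0=\int m\Bigl((\sigma U-(2-\psi)R)^2+(\sigma V+\psi K_1rR)^2+\bigl(\mathcal V+(n^2-1)(1+t)^2\bigr)R^2\Bigr),
\end{equation}
where, with $J(\sH)=Y\sH^2+(1-Y\sH)^2=x+Y(1+Y)(\sH-x)^2$,
\begin{equation}\label{V}
\mathcal V=\Lambda t^2+(1-t^2)Y\bigl((\Lambda-4)\sH-r\sH_r\bigr)-(1-t)^2YJ(\sH).
\end{equation}
Since $\Lambda-4=\nu r^2-4b^2/r_b^2$, we have
\begin{equation}\label{V0}
\mathcal V\geq\min\{1,t^2\}\nu r^2+Y\mathcal V_0,\qquad \mathcal V_0:=\frac{4(\beta^2-b^2\sH)}{r_b^2}-(1-t^2)r\sH_r-(1-t)^2J(\sH).
\end{equation}
When $K=0$, simply $\mathcal V=0$.

\step{3. An explicit choice.}
Let $\mathsf a=2$ if $|K_1|\geq b^{-2/3}$, and $\mathsf a=\frac54$ otherwise. Take
\[
\sH=x+\frac{\mathsf a}2\Bigl(\log\frac1{1-x}-x\Bigr)\quad\text{for }r\geq b,
\]
and extend it as a constant to $r\leq b$. As $Y(b)=O(1/L)$, we have $x\leq\sH\leq\log(1+1/Y)$ and $J\leq2$ everywhere. Comparing Taylor coefficients gives $\log\frac1{1-x}-x\leq\frac23x^2(1-x)^{-1/2}$. Hence, for $r\geq b$,
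\begin{equation}\label{HJ}
-r\sH_r=2x-(2-\mathsf a)x^2,\qquad J\leq x+\tfrac19\mathsf a^2x^2 .
\end{equation}

Suppose that $|K_1|\geq b^{-1/4}$. Then $\sH\leq\frac{15}{16}L+O(1)$, so $b^2\sH\leq\frac{19}{20}\beta^2$. Thus $\mathcal V_0\geq cL$ on $r\leq b$. For $r\geq b$,
\[
\frac{4(\beta^2-b^2\sH)}{r_b^2}=\frac{4t^2}Y\cdot\frac{1-b^2\sH/\beta^2}{1+b^2/r^2}\geq4t^2(x+x^2)-\frac CLx^2 .
\]
Indeed, the second factor is at least $\frac1{40}$, which suffices for $Y\leq\frac1{100}$. For larger $Y$ it is $1-O(x/L)$, and $1/Y\geq x+x^2$. Together with~\eqref{HJ}, this yields
\[
\mathcal V_0\geq(1+t)^2x(1-x)+\Bigl[(1+t)^2+4t^2-(2-\mathsf a)(1-t^2)-\tfrac19\mathsf a^2(1-t)^2-\tfrac CL\Bigr]x^2 .
\]
The bracket is at least $c$. For $\mathsf a=2$, use $(1-t)^2\leq2((1+t)^2+4t^2)$. For $\mathsf a=\frac54$, we have $t=o(1)$ and the bracket tends to $\frac{11}{144}$. In particular $\mathcal V\geq0$, and integrating over $r\leq b$ proves~(ii) for $|K|\geq b^{-1/4}$.

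If $|K_1|<b^{-1/4}$, then $t=o(1)$ and $Y(b)\sH(b)=o(b)$. Dropping $\beta^2$ in~\eqref{V0} and using~\eqref{HJ}, we get $\mathcal V\geq cYx-b$.

Note that $Yx\leq C\Lambda$, and that $t^2\geq\frac14$ when $|1+t|\leq\frac12$. In all cases, then,
\begin{equation}\label{Vlow}
\mathcal V\geq c\delta Yx-b\,\mathbf 1_{\{|K_1|<b^{-1/4}\}},\qquad\text{and}\qquad \mathcal V\geq c\delta\Lambda\quad\text{if }|1+t|\leq\tfrac12 .
\end{equation}

\step{4. Proof of (i).}
Both $(Y\sH)^2$ and $\psi^2Y$ are $O(Yx)$. Hence~\eqref{squares} and~\eqref{Vlow} show that
\[
\int m\Bigl((\sigma U-(1+t)R)^2+\sigma^2V^2+\bigl(Yx+(n^2-1)(1+t)^2\bigr)R^2\Bigr)\leq CL^2\Bigl(Q_0+Cb\int m\sigma^2R^2\Bigr).
\]
For $n\geq2$, the left side controls $\int m\sigma^2|\xi|^2$. For $n=1$, we have $rR_r=U-R+KrV$, so it controls $\sigma^2\int mxr^2R_r^2$. We then use $R^2=xR^2+YxR^2$ and the inequality
\[
\int mx(R-\bar R)^2\leq C\int mxr^2R_r^2 .
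\]
To prove the latter, first replace $mx$ by $r_b^{-4}\mathbf 1_{\{r<\rho\}}$, with $\rho\geq b$. In the variable $\tau=\log(r/b)$, this is Poincar\'e's inequality for the weight $\cosh^{-2}\tau$ on a half-line containing $(-\infty,0]$. Then superpose over $\rho$, using that $x\chi$ is decreasing and comparable to a constant on $[0,b]$.

In both cases the term with $b$ is absorbed, and $\int m\sigma^2|\xi|^2\leq CL^2Q_0$. Finally, $\int m\Lambda R^2$ is controlled through~\eqref{Q0} if $|1+t|\geq\frac12$, and through~\eqref{Vlow} otherwise.

\step{5. Long waves.}
It remains to prove~(ii) for $b^{1/10}\leq|K|\leq b^{-1/4}$. Let $\xi^0$ be the mode with $R=U=1$ and $V=0$. By~\eqref{squares} with $\sH=0$,
\[
Q_0(\xi^0,\xi)=\int m\bigl((1-t)Kr\,\sigma V+\Lambda t^2R\bigr)=O(L^C|K|\,\|\xi\|).
\]
By~(i), the minimum of $Q_0$ under the constraint $\bar R=1$ is attained, and the minimizer satisfies
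\begin{equation}\label{R1}
\int m(1+\Lambda)(R-1)^2\leq L^CK^2 .
\end{equation}

For $0<\rho\leq1$, let $\Gamma_\rho$ solve $-r\partial_r\Gamma=1-Y\Gamma^2$ on $(0,\rho]$, with $\Gamma(\rho)=0$. Then $0\leq\Gamma_\rho\leq Y^{-1/2}$, and
\[
\Gamma_\rho(r)=\log\frac\rho r-K^2\int_r^\rho\Gamma_\rho(r')^2r'\,dr' .
\]
If $\rho\geq\frac12$ and $r\leq\frac18$, the subtracted term is at least $c\min\{1,K^2\}$. Indeed, either it exceeds $\frac12\log2$, or $\Gamma_\rho\geq\frac12\log2$ on $[\rho/4,\rho/2]$. The function $\sH_\rho=\Gamma_\rho/(1+Y\Gamma_\rho)$ satisfies $-r\partial_r\sH_\rho=J(\sH_\rho)\leq2$. We now choose
\[
\sH(r)=\frac1{\chi(r)}\int_r^1\sH_\rho(r)\,|\chi_r(\rho)|\,d\rho .
\]
By convexity of $J$, we have $J(\sH)\leq2$ and $\nu r^2\sH-r\sH_r=-r(\chi\sH)_r/\chi\geq J(\sH)$. So~\eqref{V} gives
\[
\mathcal V\geq Y\bigl(\beta^2/h-4b^2\sH/r_b^2-5|t|\bigr).
\]
Moreover $\sH_\rho\leq\Gamma_\rho$, so $\chi\sH\leq\int_r^1\chi\,d\rho/\rho-c\min\{1,K^2\}\mathbf 1_{\{r\leq1/8\}}$. Integrating by parts,
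\[
\int m\,\frac{4b^2r^2}{r_b^2}\sH=\int_0^1\Bigl(\frac{r^4}{r_b^4}\Bigr)_r\chi\sH\,dr\leq T_0-c\min\{1,K^2\}.
\]

Insert the minimizer in~\eqref{squares} and divide by $K^2$. By~\eqref{R1}, replacing $R^2$ by $1$ in the terms with $\beta^2$ and $\sH$ costs at most $L^Cb^2(b^{-1}|K|+K^2)$. The term with $|t|$ is at most $L^Cb|K|(1+K^2)$. Therefore
\[
Q_0/K^2\geq T+c\min\{1,K^2\}-L^Cb^{1/4}.
\]
Since $K^2\geq b^{1/5}$, this proves~(ii).
\end{proof}

\section{A stable ring in Euclidean space}\label{sec:ring}

For small $b$, fix the quadratic irrational $\iota$ so that $k=\iota/\beta$ lies in $[\sqrt b,2\sqrt b]$ whenever $|T|\leq b^{1/3}$. We regard $T$ as a parameter, which determines $\beta$ and $k$. The notation $O^*(k^j)$ stands for a quantity bounded by $k^{j-\vartheta}$, for every $\vartheta>0$, once $b$ is small in terms of $\vartheta$. In this section a prime denotes $\partial_z$.

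\subsection{Tubular charts and the bending stiffness}

Let $\mathsf R(z)\in SO(3)$ be a frame with small strain $\Omega(z)\in\RR^3$, defined by $\mathsf R^{-1}\mathsf R'=\Omega\times$. Let $\mathsf c$ be a curve with $\mathsf c'=\mathsf Re_3$. Define
\[
\Phi_{\mathsf R}(y,z)=\mathsf c(z)+\mathsf R(z)\Theta,\qquad \Theta=\phi\bigl((\Omega\times y)\cdot e_3\bigr)\,y,
\]
where $\phi(t)^2+\frac23t\phi(t)^3=1$ and $\phi(0)=1$. The Jacobian is $(1+t\phi)\phi\,\partial_t(t\phi)=1$. The induced metric
\[
G_\Omega=|d\Theta+(e_3+\Omega\times\Theta)dz|^2
\]
is a smooth function of $(y,\Omega,\Omega')$. Let $G^{(1)}$ and $G^{(2)}$ be its first and second derivatives with respect to $\Omega$ at zero. Terms odd in $y$ integrate to zero, so
\begin{equation}\label{torque}
\tfrac12\int m\,G^{(1)}[\Omega](D,D)=\beta T_0\,\overline{\Omega_3},
\end{equation}
where the bar is the mean in $z$. Along a family of frames $\mathsf R\exp(\tau\,\omega\times)$, we have
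\begin{equation}\label{strain}
\dot\Omega=\omega'+\Omega\times\omega,\qquad \ddot\Omega=\dot\Omega\times\omega .
\end{equation}
For $\Omega\perp e_3$, consider
\[
\mathcal B(\Omega,\xi)=Q_0(\xi)+2\mathcal C(G^{(1)}[\Omega],\xi)+\tfrac12\int m\,G^{(2)}[\Omega,\Omega](D,D).
\]
This form is invariant under the torus action. The strain $\Omega_1+i\Omega_2=\hat\Omega e^{-iKz}$ belongs to the modes $\pm(1,K)$. We write $\mathsf A(K)|\hat\Omega|^2$ for the minimum of $\mathcal B(\Omega,\xi)$ over centered $\xi$.

\begin{lemma}\label{lem:stiff}
We have $\mathsf A(K)\geq c$ for $|K|\leq1$.
\end{lemma}

\begin{proof}
Let first $|K|\geq b^{1/10}$, and use the column of period $2\pi/|K|$. Take $\omega_1+i\omega_2=e^{-iKz}$, $\omega_3=0$, and the frames $\exp(\tau\,\omega\times)$. The curves $\mathsf c$ are helices whose axial period is multiplied by $\cos\tau$. We restore the period with the linear map $\operatorname{diag}(\sqrt{\cos\tau},\sqrt{\cos\tau},1/\cos\tau)$. This changes the second derivative of the energy by $T/2$.

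The initial velocity of these charts is
\[
\xi_\omega=\dot{\mathsf c}+\omega\times y-\tfrac13((\omega'\times y)\cdot e_3)\,y,
\]
where $\dot{\mathsf c}'=\omega\times e_3$ and $\dot{\mathsf c}$ has zero mean. It has $|\bar R|=|K|^{-1}(1+O(b^2))$. By~\eqref{chart} and~\eqref{torque},
\[
Q_0(\xi_\omega+\xi)=\mathcal B(\omega',\xi)+O(|T|+\beta T_0).
\]
Proposition~\ref{prop:column} now gives $K^2\mathsf A(K)\geq cK^2-Cb^{1/3}$, which is the claim in this range.

For $|K|\leq1$, use~\eqref{div} to eliminate $U$. Then $\|\xi\|^2$ is uniformly equivalent to $\int m(r^2R_r^2+(1+\Lambda)R^2+V^2)$. In the variables $(\hat\Omega,R,V)$, the form $\mathcal B$ is a polynomial in $K$ with coefficients of norm at most $L^C$. By Proposition~\ref{prop:column}(i), $\mathsf A$ is Lipschitz with constant $L^C$. This covers $|K|\leq b^{1/10}$.
\end{proof}

\subsection{Existence of the ring}

Take $\Omega_0=-ke_2$, $\mathsf R_0=\exp(z\,\Omega_0\times)$ and $\mathsf c=k^{-1}\mathsf R_0e_1$. Then $\Phi=\Phi_{\mathsf R_0}$ embeds $M_2$ around a circle of radius $1/k$ with axis $e_2$. Translations in $z$ correspond to rotations about this axis.

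\begin{proposition}\label{prop:ring}
For small $b$ there is $T\in(-b^{1/3},b^{1/3})$ such that $\cF$, with $G=G_{\Omega_0}$ and $\mathcal U=\operatorname{span}\{\mu_0\cos\theta,\mu_0\sin\theta\}$, has a $z$-independent zero with $\mu=0$. It satisfies $|\x|_l+|\mathbf c|_l=O^*(k)$ for each $l$. Moreover, for every periodic strain $\Omega$,
\begin{equation}\label{moment}
\frac d{d\tau}\Big|_{\tau=0}\mathcal E(X,G_{\Omega_0+\tau\Omega})=\bigl(\mathsf A(0)\Omega_0+O^*(k^2)\bigr)\cdot\overline\Omega .
\end{equation}
\end{proposition}

\begin{proof}
We work in the $z$-independent class. For the column, $\ker\ell$ is the space of centered fields. A mode with $V=0$ and $R$ equal to $b$ times a cutoff in $r/b$ gives a bounded right inverse of $\ell$. By Proposition~\ref{prop:column}(i) and~\eqref{QQ0}, hypothesis~\eqref{H} holds for $|\x|_a\leq B^{-1}$, with $B$ a power of $L$. Also $|\cF(0)|_0\leq L^Ck$. Proposition~\ref{prop:NM} gives a zero of size $O^*(k)$, which is continuous in $T$.

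To remove the multiplier, consider the volume-preserving charts
\begin{equation}\label{stretch}
\Phi_\tau(y,z)=e^\tau\Phi(e^{-3\tau/2}y,z),\qquad G_\tau=e^{-\tau}|dy|^2+e^{2\tau}dz^2+O(k).
\end{equation}
Their velocity $\xi_*$ satisfies $k\xi_*=e_1+O^*(k)$. By~\eqref{var},
\[
\ell_\mu(\xi_*)=\tfrac12T+O^*(k).
\]
This changes sign between $T=-b^{1/3}$ and $T=b^{1/3}$, so it vanishes for some $T$. The translation along the axis pulls back to $e_2+O^*(k)$. It preserves the energy, so $\ell_\mu$ vanishes on it too. The two fields pair nondegenerately with $\mathcal U$, and hence $\mu=0$.

By $z$-independence, the derivative in~\eqref{moment} depends only on $\overline\Omega$, so let $\Omega$ be constant. Expand $\cF=0$ about the column and apply Proposition~\ref{prop:inverse} there. This gives $X-\id=\xi^1+O^*(k^2)$, where $\xi^1$ is centered and
\[
Q_0(\xi^1,\cdot)+\mathcal C(G^{(1)}[\Omega_0],\cdot)=0
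\]
on centered fields. That is, $\xi^1$ minimizes $\mathcal B(\Omega_0,\cdot)$. By~\eqref{torque}, the derivative equals
\[
\beta T_0\Omega_3+\mathcal C(G^{(1)}[\Omega],\xi^1)+\tfrac12\int m\,G^{(2)}[\Omega_0,\Omega](D,D)+O^*(k^2)|\Omega| .
\]
By rotation invariance, the two middle terms add up to $\mathsf A(0)\Omega_0\cdot\Omega$. Finally, $\beta T_0=O^*(k^2)$.
\end{proof}

\subsection{The second variation}

\begin{proposition}\label{prop:hess}
For small $b$, the form $Q$ of the ring is nonnegative on the full space $\cH$. Its kernel is the five-dimensional image of the Killing fields of $\RR^3$, and $Q$ is coercive on any closed complement of this kernel.
\end{proposition}

\begin{proof}
The form is invariant under translations in $z$. So the real subspaces $\cH_j$ of fields with $|K|=jk$ are orthogonal for $Q$ and for the norm. Killing fields lie in the kernel by~\eqref{chart}. Proposition~\ref{prop:column}(i) and~\eqref{QQ0} give $Q\geq L^{-C}\|\cdot\|^2$ on centered fields, and on all of $\cH_j$ when $jk\geq4/\beta$.

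The centered fields have codimension two in $\cH_0$, and four in each of the other $\cH_j$. For the finitely many remaining $j$, we exhibit that many additional directions. Below, $\xi\in\cH_j$ is centered.

\step{The case $j=0$.}
We add the axial translation and $\xi_*$. For the charts~\eqref{stretch}, $\dot g$ is torus invariant up to $O^*(k)$, so $\mathcal C(\dot g,\xi)=O^*(k)\|\xi\|$. Also $\frac12\int m\,\ddot g(D,D)\geq\frac12T_0-O^*(k)$. By~\eqref{chart}, $Q(t\xi_*+\xi)\geq t^2+L^{-C}\|\xi\|^2$.

\step{The case $j=1$.}
We add the two translations in the plane of the circle, and $k$ times the two rotations about its diameters. Up to signs and errors $O^*(k)$, their $y$-components are $e_i\cos kz$ and $e_i\sin kz$, $i=1,2$. Hence they span a complement of the centered fields.

\step{The case $2\leq j\leq1/k$.}
Let $\omega_1,\omega_2$ be combinations of $\cos jkz$ and $\sin jkz$, and let $\omega_3$ be the primitive of $-k\omega_1$ with zero mean. Then $\omega_1'=kj^2\omega_3$. Consider the frames
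\[
\mathsf R_\tau=\mathsf R_0\exp\bigl((\tau\omega+t(\tau)e_1)\times\bigr).
\]
The curve $\mathsf c$ closes if $\mathsf R_\tau e_3$ has zero mean. The components orthogonal to $e_2$ have zero mean by $j$-fold symmetry. The implicit function theorem takes care of the last component, with $\dot t(0)=0$ and $\ddot t(0)=\overline{\omega_2\omega_3}$. If we keep the mean of $\mathsf c$ at the origin, the velocity $\xi_\omega$ of the charts $\Phi_{\mathsf R_\tau}$ lies in $\cH_j$. By~\eqref{strain},
\[
\dot\Omega=\bigl((1-j^{-2})\omega_1',\ \omega_2',\ 0\bigr),\qquad \ddot\Omega=\dot\Omega\times\omega+k\ddot t(0)e_3 .
\]
In terms of supremum norms, it follows that
\[
|\ddot\Omega|\leq Ck^{-1}|\dot\Omega|^2,\qquad \Omega_0\cdot\ddot\Omega=k^2(j^2-1)\omega_3^2\geq0 .
\]
By~\eqref{moment}, the contribution of $\ddot\Omega$ to~\eqref{chart} is at least $-O^*(k)|\dot\Omega|^2$. Since $jk\leq1$, the other terms differ from $\mathcal B(\dot\Omega,\xi)$ by $O^*(k)(|\dot\Omega|^2+\|\xi\|^2)$.

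Lemma~\ref{lem:stiff} gives $\mathcal B\geq c|\dot\Omega|^2$, while~\eqref{Cbound} gives $\mathcal B\geq\frac12Q_0(\xi)-L^C|\dot\Omega|^2$. Combining these bounds,
\[
Q(\xi_\omega+\xi)\geq L^{-C}\bigl(|\dot\Omega|^2+\|\xi\|^2\bigr).
\]
In particular, the fields $\xi_\omega$ form a four-dimensional complement of the centered fields, and $Q$ is coercive on $\cH_j$.

\step{The case $1\leq jk\leq4/\beta$.}
Put $K=jk$, and let $\zeta(z)\in\RR^2$ be a combination of $\cos Kz$ and $\sin Kz$. Let $\phi_*$ be a cutoff equal to one on $[0,1]$ and to zero beyond $2$. We compose $\Phi$ with the flow of the divergence-free field
\[
(\partial_{y_2},-\partial_{y_1},0)\bigl[\phi_*(Kr)(\zeta_1y_2-\zeta_2y_1)\bigr],
\]
which equals $\zeta$ on $r\leq b$. Call the resulting velocity $\xi_\zeta$. The tensors $\dot G$ and $\ddot G$ have sizes $K|\zeta|$ and $K^2|\zeta|^2$. They vary on the scale $1/K$ and are supported in $r\leq2/K$. Near this set $|X-\id|=O^*(k)/K$. Hence the right side of~\eqref{chart} differs from its value for the column by $O^*(k)(K^2|\zeta|^2+\|\xi\|^2)$.

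The value for the column is at least $cK^2|\zeta|^2$ by Proposition~\ref{prop:column}. It is at least $\frac12Q_0(\xi)-L^CK^2|\zeta|^2$ by~\eqref{Cbound}. We conclude as in the previous case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ring}]
Fix $b$ so small that Propositions~\ref{prop:ring} and~\ref{prop:hess} apply. The map $X$ is $C^1$-close to the inclusion, so it is an embedding. Lemma~\ref{lem:rec} gives a smooth axisymmetric flow supported on $\Phi(X(M))$. It is not localizable, since $\RR^3$ has no closed geodesics.

For the column, $g(D,D)=\beta^2+2s$. By~\eqref{h}, the parenthesis in~\eqref{bern} is then
\[
2h-\tfrac12(\beta^2+r^2)\leq-\tfrac12h\nu r_b^2\leq-\tfrac16\delta r_b^2 .
\]
For the ring it changes by $O^*(k)r_b^2$, so it is negative on $[0,\frac12]$. This proves property~(ii) in Theorem~\ref{thm:main}.

Stability follows from~\eqref{var} and Proposition~\ref{prop:hess}. In the case of equality, $\dot\varphi_0-Y$ has $w=\eta=0$ for some Killing field $Y$, and hence commutes with $u$. A dilation makes the support as small as desired.
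\end{proof}

\section{Flows on closed manifolds}\label{sec:closed}

We now fix $b$ and the ring $\x_0$. Constants may depend on both.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The Euclidean case has been proved, so let $N$ be closed.

\step{Volume-preserving charts.}
Let $\mathcal O$ be the orthonormal frame bundle, which is compact. For $\mathsf f\in\mathcal O$, let $\mathsf J_{\mathsf f}$ be the volume density in the normal coordinates $\exp_{\mathsf f}$. The radial map
\[
\Upsilon_{\mathsf f}(v)=\Bigl(3\int_0^1t^2\mathsf J_{\mathsf f}(tv)\,dt\Bigr)^{1/3}v=v+O(|v|^3)
\]
has Jacobian $\mathsf J_{\mathsf f}$. For small $\varepsilon$, the map
\[
\Phi_{\mathsf f}=\exp_{\mathsf f}\circ\Upsilon_{\mathsf f}^{-1}\circ(\varepsilon\Phi)
\]
is therefore a volume-preserving embedding of $M_2$ into $(N,\varepsilon^{-2}\mathsf g)$. The induced metric $G_{\mathsf f}$ is smooth in $\mathsf f$. It equals $G_{\Omega_0}+O(\varepsilon^2)$ in every norm, uniformly on $\mathcal O$.

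\step{The problem with multipliers.}
Let $\mathcal U$ be spanned by $\mu_0\sin\theta$ and the four products of $\mu_0\cos\theta$ or $\mu_0\sin\theta$ with $\cos kz$ or $\sin kz$. The ring satisfies the four new constraints by $z$-independence. By the cases $j=0,1$ of Proposition~\ref{prop:hess}, $\ell$ maps the kernel of $Q$ isomorphically onto $\mathcal U^*$. So~\eqref{H} holds at the ring, in the class of all tensors, for some $B$.

By Lemma~\ref{lem:bdd}, the hypothesis persists, with a larger $B$, for nearby $\x$ and $G$. For small $\varepsilon$, Proposition~\ref{prop:NM} gives zeros $\x_{\mathsf f}$ for the metrics $G_{\mathsf f}$. They are $C^1$ in $\mathsf f$, and they tend to $\x_0$ uniformly in $\mathsf f$ as $\varepsilon\to0$.

\step{The multipliers vanish at a minimum.}
Let $\mathsf f$ minimize $\mathsf E(\mathsf f)=\mathcal E(X_{\mathsf f},G_{\mathsf f})$ over $\mathcal O$. Given a Killing field $Y(v)=v_0+\omega\times v$ of $\RR^3$, define a curve $\mathsf f_\tau$ through $\mathsf f$ as follows. Transport $\mathsf f$ in parallel along the geodesic with velocity $\varepsilon\mathsf f(v_0)$, and rotate it with angular velocity $\omega$.

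Let $\xi_\tau$ be the velocity of $\Phi_{\mathsf f_\tau}\circ X_{\mathsf f_\tau}$, pulled back to $M$. It is divergence free. The part coming from the variation of $X_{\mathsf f_\tau}$ lies in $\ker\ell$, because the constraints hold for all $\tau$. At $\tau=0$, the other part tends to the pullback of $Y$ as $\varepsilon\to0$. Hence, for small $\varepsilon$, the functionals $\ell(\xi_0)$ fill $\mathcal U^*$ as $Y$ varies. By~\eqref{var},
\begin{equation}\label{red}
\frac d{d\tau}\mathsf E(\mathsf f_\tau)=\ell_{\mu(\tau)}(\xi_\tau),
\end{equation}
where $\mu(\tau)$ is the multiplier at $\mathsf f_\tau$. The left side vanishes at $\tau=0$ for every $Y$. Therefore $\mu(0)=0$.

Lemma~\ref{lem:rec} now gives a smooth solution for $\varepsilon^{-2}\mathsf g$. After multiplying the pressure by $\varepsilon^2$, it is a solution for $\mathsf g$. Its support lies in a ball of radius $C\varepsilon$. A small ball contains no closed geodesic, so~(i) holds. The strict negativity of the parenthesis in~\eqref{bern} persists, so~(ii) holds as well.

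\step{Stability.}
For each smooth $\tilde\xi\in\cH$, equation~\eqref{force} gives $-\int mA(\tilde\xi)=\ell_{\mu(\tau)}(\tilde\xi)$ along $\mathsf f_\tau$. Differentiating at $\tau=0$ and using~\eqref{var}, we get
\[
Q(\xi_0,\tilde\xi)=\ell_{\dot\mu}(\tilde\xi).
\]
Thus $\xi_0$ is $Q$-orthogonal to $\ker\ell$. Differentiating~\eqref{red} gives
\[
Q(\xi_0)=\ell_{\dot\mu}(\xi_0)=\frac{d^2}{d\tau^2}\Big|_{\tau=0}\mathsf E(\mathsf f_\tau)\geq0 .
\]
Every element of $\cH$ is the sum of such a $\xi_0$ and an element of $\ker\ell$, where $Q$ is coercive. Hence $Q\geq0$, which is~(iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surface}]
Take $\beta=0$, $k=1$ and metrics of the form $G=\tilde G(y)+dz^2$. Work with tensors that are independent of $z$ and invariant under $z\mapsto-z$. Then $X$ acts only on $y$, and~\eqref{force} with $\mu=0$ is the Euler equation on a disc.

All nonzero modes have $K=0$ and $|\sigma|\geq1$. Sections~\ref{sec:form} and~\ref{sec:solv} therefore apply in this class, as neither $\beta\geq b$ nor the irrationality of $\iota$ is needed for such modes. At $K=0$ the form $Q_0$ does not depend on $\beta$. By Proposition~\ref{prop:column}(i), it is coercive on centered fields, and the two translations span a complement contained in its kernel.

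We can thus repeat the preceding proof with $\x_0=0$, $\Phi=\id$ and $\mathcal U=\operatorname{span}\{\mu_0\cos\theta,\mu_0\sin\theta\}$. We use the frame bundle of the surface and the radial map $(2\int_0^1t\,\mathsf J_{\mathsf f}(tv)\,dt)^{1/2}v$.
\end{proof}

\end{document}
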